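\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\be}{\bar\eta}
\newcommand{\GAF}{\mathrm{GAF}}
\newcommand{\Gin}{\mathrm{Gin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Quo}{Quo}
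\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[A transition in the eigenvalue correlations]{A sharp transition in the eigenvalue correlations of a non-selfadjoint operator under random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Hager's operator $P_h=hD_x+g(x)$ on the circle, perturbed by $\delta$ times a complex Gaussian matrix. The coupling constant ranges from the exponentially small size at which the spectrum becomes unstable up to $o(h^{1/2})$, which is the largest size for which the perturbation tends to zero in norm. We find the local limits of all $k$-point eigenvalue densities, uniformly up to the diagonals.

The limit changes at $\delta^2\sim 2h/(\sigma\log h^{-1})$, where $\sigma$ is the classical density. Below this value the eigenvalues are correlated like the zeros of the planar Gaussian analytic function, and above it like the Ginibre ensemble. In a window of relative width $1/\log h^{-1}$ the densities converge to a one-parameter family joining the two.
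\end{abstract}

\maketitle

\section{Introduction}

A very small perturbation can move the eigenvalues of a non-normal operator by a macroscopic amount \cite{TE}. For semiclassical operators with a small random perturbation, M.~Hager \cite{Ha} and M.~Hager and J.~Sj\"ostrand \cite{HS} showed that the eigenvalues spread over the range of the principal symbol according to a Weyl law. M.~Vogel \cite{Vo14} described their average density for Hager's model operator, which is recalled below.

Correlations were first studied by Vogel in \cite{Vo17}. For coupling constants $\e^{-1/Ch}<\delta\ll h^{\kappa}$, $\kappa>5.2$, he computed the $2$-point density at distances $h^{3/5}\ll|z-w|\le 1/C$. Its scaling limit is that of the zeros of the planar Gaussian analytic function (GAF). He proved quadratic repulsion down to the distance $h^{4/7}$ and conjectured that it persists at all smaller distances.

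S.~Nonnenmacher and M.~Vogel \cite{NV} then treated general one-dimensional pseudodifferential operators and non-Gaussian perturbations. They proved that the rescaled spectrum converges in law to the zeros of a function built from GAFs, and that the correlation measures converge weakly. In their work too, the entries of the random matrix are smaller than $h^5$.

For a deterministic matrix with a much larger Gaussian perturbation one finds instead the statistics of the Ginibre ensemble. See \cite{ASS,Zh} for noise of fixed strength, and A.~Maltsev and M.~Osman \cite{MO} for weak noise added to a matrix whose singular values have positive density at the origin. These results do not cover Hager's operator with a perturbation of norm $o(1)$. To our knowledge it was not known how far the GAF statistics extend, nor what replaces them. This paper answers both questions for Hager's model.

\medskip
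\paragraph{\textbf{Hager's model operator}}
On $L^2(S^1)$, $S^1=\R/2\pi\mathbb{Z}$, let
\[
 P_h=hD_x+g(x),\qquad D_x=-i\partial_x,\qquad g\in C^\infty(S^1;\C),
\]
where $\Ima g$ has exactly two critical points, both non-degenerate. The range of the symbol $\xi+g(x)$ is the strip $\Sigma=\{\min\Ima g\le\Ima z\le\max\Ima g\}$.

Fix $z_0$ in the interior of $\Sigma$. The equation $\Ima g(x)=\Ima z_0$ has two solutions $x_\pm$, labelled so that $\omega_\pm:=\mp\Ima g'(x_\pm)>0$ and lifted to $\R$ so that $x_--2\pi<x_+<x_-$. The classical density and the action at $z_0$ are
\[
 \sigma=\frac1{\omega_+}+\frac1{\omega_-},\qquad
 S=\min\Big(\Ima\int_{x_+}^{x_-}(z_0-g)\,dx,\ \Ima\int_{x_+}^{x_--2\pi}(z_0-g)\,dx\Big)>0 .
\]
We also write $\gamma=\sigma/2$.

\medskip
\paragraph{\textbf{Adding a random perturbation}}
Let $\Pi$ be the orthogonal projection onto the span of the functions $\e^{ijx}$, $|j|\le C_1/h$. We identify this space with $\C^n$, so that $n\asymp1/h$. Let $Q$ be an $n\times n$ matrix with independent $\cN_\C(0,1)$ entries, extended by zero to $L^2(S^1)$. We consider
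\[
 P_h^\delta=P_h+\delta Q,\qquad\text{and put}\qquad \beta=h/\delta^2 .
\]

\begin{hypo}\label{hyp}
We have $C_1\ge\|g-z_0\|_\infty+4$. For some $\epsilon_0>0$ the coupling constant satisfies, as $h\to0$,
\[
 \e^{-(S-\epsilon_0)/h}\le\delta=o(h^{1/2}).
\]
\end{hypo}

\begin{rem}
Since $\|Q\|\asymp h^{-1/2}$, the upper bound says exactly that $\|\delta Q\|\to0$ in probability. Equivalently, $\beta\to\infty$. The exponent $S$ in the lower bound cannot be increased. Indeed, away from the line carrying the spectrum of $P_h$, the resolvent has norm $\e^{(S+o(1))/h}$ near $z_0$ \cite{Vo14}, so a smaller perturbation creates no eigenvalues there.
\end{rem}

As in \cite{Vo17}, we discard an event of exponentially small probability. Fix $C_0\ge8C_1$ and let
\[
 \cB=\{\|Q\|_{\mathrm{HS}}\le C_0/h,\ \|\delta Q\|\le\beta^{-1/4}\}.
\]
Its probability is at least $1-\e^{-c/h}$. For $\delta\le h^2$ the second condition follows from the first, and $\cB$ is the ball used in \cite{Vo17}.

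\section{Main Results}

Write the eigenvalues of $P_h^\delta$ as $z_0+h^{1/2}w$. The $k$-point intensity measure $\nu_k$ of the rescaled eigenvalues is given by
\[
 \int\varphi\,d\nu_k=\E\Big[1_\cB\sum_{w_1,\dots,w_k\ \text{distinct}}\varphi(w_1,\dots,w_k)\Big].
\]
Let $\Delta=\prod_{i<j}(w_i-w_j)$. We write $|\Delta|^2r_k^{\GAF}$ for the $k$-point density of the zeros of the GAF with covariance $\e^{\gamma w\overline{w'}}$, and
\[
 |\Delta|^2r_k^{\Gin}=\Big(\frac\gamma\pi\Big)^k\e^{-\gamma\sum|w_j|^2}\det\big(\e^{\gamma w_i\bar w_j}\big)_{i,j\le k}
\]
for that of the Ginibre process. Both processes have intensity $\gamma/\pi$. The functions $r_k^{\GAF}$ and $r_k^{\Gin}$ are continuous and positive on all of $\C^k$; for the GAF see \cite{NS}.

The transition is governed by a deterministic number $\Lambda$, defined in \eqref{Lambda}. It is the sum of the squared singular values of $h^{1/2}\Pi(P_h-z_0)^{-1}\Pi$, with the largest one omitted. We shall show that $\Lambda=\gamma\log h^{-1}+\mO(1)$, and we put
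\begin{equation}\label{theta}
 \theta:=\beta-\Lambda=\frac h{\delta^2}-\frac\sigma2\log\frac1h+\mO(1).
\end{equation}

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp} and let $k\ge1$. On each compact subset of $\C^k$, for $h$ small enough, $\nu_k$ has a density $|\Delta|^2r_k$. The following limits hold uniformly on compact subsets of $\C^k$, diagonals included.
\begin{itemize}
\item[(I)] If $\theta\to+\infty$, then $r_k\to r_k^{\GAF}$.
\item[(II)] If $\theta\to\theta_*\in\R$, then $r_k\to r_k^{\theta_*}$, a continuous function that depends only on $\theta_*$ and $\omega_\pm$.
\item[(III)] If $\theta\to-\infty$, then $r_k\to r_k^{\Gin}$.
\end{itemize}
Moreover, $r_k^{\theta_*}$ depends continuously on $\theta_*$. It tends to $r_k^{\GAF}$ as $\theta_*\to+\infty$ and to $r_k^{\Gin}$ as $\theta_*\to-\infty$.
\end{thm}

Every sequence $(h,\delta)$ allowed by Hypothesis \ref{hyp} has a subsequence of one of these three types, so the list of limits is complete. The last assertion shows that the transition takes place on the scale $1$ in $\theta$.

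\subsection{The critical coupling constant}

\begin{cor}\label{thr}
Assume Hypothesis \ref{hyp} and let $\delta_c^2=2h/(\sigma\log h^{-1})$. The point process of rescaled eigenvalues converges in law to the zeros of the GAF if $\limsup\delta/\delta_c<1$, and to the Ginibre process if $\liminf\delta/\delta_c>1$. The same conclusions hold throughout cases (I) and (III) respectively.
\end{cor}

Since $\sigma$ depends on $\Ima z_0$, the two phases can coexist in one spectrum. For $g=\e^{-ix}$ we have $\sigma=2(1-(\Ima z_0)^2)^{-1/2}$. If $\delta^2=ah/\log h^{-1}$ with $0<a<1$, the statistics are those of the GAF for $|\Ima z_0|<\sqrt{1-a^2}$ and those of Ginibre for $\sqrt{1-a^2}<|\Ima z_0|<1$.

\subsection{$2$-point correlation function}

\begin{cor}\label{two}
Assume Hypothesis \ref{hyp}. Let $D^\delta(z_1,z_2)$ be the $2$-point density of the eigenvalues of $P_h^\delta$ on $\cB$, and let $t=\sigma|z_1-z_2|^2/4h$. Uniformly for $z_1\ne z_2$ with $|z_j-z_0|=\mO(h^{1/2})$,
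\[
 D^\delta(z_1,z_2)=(1+o(1))\Big(\frac{\sigma}{2\pi h}\Big)^2\times
 \begin{cases}
 \dfrac{(\sinh^2t+t^2)\cosh t-2t\sinh t}{\sinh^3t},&\theta\to+\infty,\\[2mm]
 1-\e^{-2t},&\theta\to-\infty.
 \end{cases}
\]
In particular, for all $0<|z_1-z_2|\ll h^{1/2}$, the density is asymptotic to $\sigma^3|z_1-z_2|^2/(16\pi^2h^3)$ in the first case and to twice this quantity in the second.
\end{cor}

This proves the quadratic repulsion conjectured in \cite{Vo17}, with the constant found there, and shows that the constant doubles across the transition.

\begin{rem}
Our results are local and come without a rate. For distances $\gg h^{1/2}$, and for explicit error terms, \cite{Vo17} remains the reference in its range of $\delta$. We do not treat the boundary of the pseudospectrum or non-Gaussian entries. In case (II) the limit is an integral that we do not evaluate in closed form, and we prove convergence of the densities only.
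\end{rem}

\subsection{The method}

Normalise an eigenvector so that its squared norm is $\beta$. It is roughly a multiple of the quasimode plus a Gaussian vector of squared norm $\Lambda$, which leaves the weight $\theta$ for the quasimode. When $\theta\to+\infty$ the quasimode decides the local statistics. When $\theta\to-\infty$ it plays no distinguished role. A logarithmic scale has also been predicted for random diagonal matrices with Gaussian noise \cite{Fy}.

We start from an exact formula that combines the partial Schur decomposition \cite{EKS,MO} with the Kac--Rice formula for eigenvectors \cite{Fy} and a duality for characteristic polynomials \cite{LZ,MO}. Case (III) follows the general scheme of \cite{MO}, with different estimates. Case (I) uses a Grushin problem, as in \cite{Ha,Vo17,NV}, but the Neumann series used there is not available near the threshold.

\medskip
\paragraph{\textbf{Organisation of this paper}}
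Section \ref{sF} derives the formula for $\nu_k$. Section \ref{sH} compares $P_h$ with a pair of harmonic oscillators. Section \ref{sA} gives bounds valid in all three cases, and Section \ref{sR} evaluates the formula in each case. Section \ref{sP} concludes the proofs.

\medskip
\paragraph{\textbf{Notation}}
We fix $k$ and an arbitrary $R>0$. The points $w,w_1,\dots,w_k$ lie in the disc of radius $R$. Constants may depend on $k,R,g,z_0,C_0,C_1$, and $h$ is small.

The norm of a vector is $|\cdot|$, the operator norm is $\|\cdot\|$, and $\|\cdot\|_p$ is the norm of the Schatten class $S_p$. The singular values of $L$ are $s_1(L)\ge s_2(L)\ge\dots$. The Dirac mass on $\R$ or $\C$ is $\delta_0$. We write $U^{(j)}$ for the first $j$ columns of a matrix $U$, and $U^\perp$ for the orthogonal complement of its range.

We use the standard inequalities for singular values and determinants \cite{Si}. We also use hypercontractivity \cite{Ja}: a polynomial of degree $d$ in Gaussian variables has $L^p$ norm at most $(p-1)^{d/2}$ times its $L^2$ norm, for $p\ge2$.

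\section{A formula for the $k$-point intensity measure}\label{sF}

\subsection{Reduction to a matrix}

Let $A=h^{-1/2}(P_h-z_0)$. The rescaled eigenvalues are the eigenvalues of $A+\beta^{-1/2}Q$. Let $\Pi'=1-\Pi$, let $A_{ab}$ be the blocks of $A$ with respect to $\ran\Pi\oplus\ran\Pi'$, and put $\Gamma=\Pi'g\Pi=h^{1/2}A_{21}$.

The operator $\Pi'\e^{ijx}\Pi$ has rank at most $|j|$. Hence $\Gamma$ and $h^{1/2}A_{12}$ are bounded in $S_1$. By the choice of $C_1$ we have $\|(A_{22}-w)^{-1}\|\le h^{1/2}$. The rescaled eigenvalues are therefore the zeros of $\det X(w)$, where $X(w)=M(w)+\beta^{-1/2}Q$ and
\begin{equation}\label{M}
 M(w)=A_{11}-w-A_{12}(A_{22}-w)^{-1}A_{21}=M(0)-w+K(w).
\end{equation}
By the resolvent identity, $K(w)=\mO(1)\Gamma$. In particular $\|K(w)\|_1=\mO(1)$. Let $t_0(w)\le\dots\le t_{n-1}(w)$ be the singular values of $M(w)$, and set
\begin{equation}\label{Lambda}
 \Lambda=\sum_{j\ge1}t_j(0)^{-2}.
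\end{equation}

Let $\psi=\psi(hD_x)$, where the smooth function $\psi$ takes values in $[0,1]$, vanishes for $|\xi|\le C_1-2$ and equals $1$ for $|\xi|\ge C_1-1$. Since $[g,\psi]=\mO(h)$,
\begin{equation}\label{ell}
 |\psi u|\le h^{1/2}|\psi(A-w)u|+Ch|u|,\qquad \Pi'=\Pi'\psi,\qquad \Gamma=\Gamma\psi+\mO(h).
\end{equation}
The first inequality also holds for $A^*$.

\subsection{Partial Schur forms}

Let $T=Z+N$, where $Z=\diag(w_1,\dots,w_k)$ and $N$ is strictly upper triangular. Let $c_j\in\C^{j-1}$ be the part of the $j$-th column of $T$ above the diagonal. A holomorphic matrix function $F$ with $k$ columns can be written uniquely as $F(w)=(\Quo F)(w)(w-T)+\Rem F$, with $\Quo F$ holomorphic and $\Rem F$ constant. Explicitly,
\begin{equation}\label{div}
 \Rem F=\frac1{2\pi i}\oint F(\zeta)(\zeta-T)^{-1}d\zeta,\qquad
 (\Quo F)(w)=\frac1{2\pi i}\oint\frac{F(\zeta)(\zeta-T)^{-1}}{\zeta-w}\,d\zeta,
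\end{equation}
with integration over $|\zeta|=R+1$.

For $U=(u_1,\dots,u_k)\in\C^{n\times k}$ define $B=(b_1,\dots,b_k)$ and $W=(W_1,\dots,W_k)$ by
\begin{equation}\label{BW}
 M(w)U=B(w)(w-T)+W.
\end{equation}
Column by column, this reads
\begin{equation}\label{col}
 W_j=M(w_j)u_j+B^{(j-1)}(w_j)c_j,\qquad
 (w-w_j)b_j(w)=M(w)u_j+B^{(j-1)}(w)c_j-W_j.
\end{equation}
If $K$ vanished we would have $B=-U$. The next lemma controls the difference. Put $\ell=\min(h^{-1/2}\beta^{1/4},C_0/h)$. Then $\|Q\|\le\ell$ on $\cB$, and $\ell^2/n\to\infty$.

\begin{lem}\label{pair}
If $U^*U=\beta$ and $\|W\|=\mO(\ell)$, then $\|B(w)+U\|\le C\|\Gamma U\|=o(\beta^{1/2})$. In particular $B(w)$ is injective.
\end{lem}

\begin{proof}
Solve $A_{21}U+A_{22}U'=U'T$ column by column, and put $\hat U=U+U'$. Then
\[
 \|U'\|\le C(1+h^{1/2}\|T\|)^k\|\Gamma U\|.
\]
Substituting $A_{21}U=-(A_{22}-w)U'-U'(w-T)$ into \eqref{M} gives
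\[
 W=A\hat U-\hat UT,\qquad B(w)=-U+A_{12}(A_{22}-w)^{-1}U'.
\]
So it suffices to show that $\|T\|=\mO(h^{-1/2})$ and $\|\Gamma U\|=o(\beta^{1/2})$.

We have $(A-L)\hat U=\hat UT$, where $L=\beta^{-1}WU^*=o(h^{-1/2})$. Write $\hat U=VS_0$ with $V$ isometric and $S_0$ upper triangular. Then $T_0=S_0TS_0^{-1}=V^*(A-L)V$ is triangular, with bounded diagonal and with imaginary part $\mO(h^{-1/2})$. Hence $T_0=\mO(h^{-1/2})$.

Apply \eqref{ell} successively to the columns of $AV=VT_0+LV$. This gives $\|\psi V\|=o(1)$. Thus $\Pi V$ is almost isometric, so $S_0^*S_0=\beta(1+o(1))$, and both claims follow.
\end{proof}

\subsection{Counting zeros}

Put
\[
 J(w)=\det\begin{pmatrix}X(w)&B(w)\\U^*&0\end{pmatrix}.
\]
It depends on $Q$ only through the restriction of $Q$ to $U^\perp$. For $\varrho>0$ define
\begin{equation}\label{I}
 I_\varrho=\frac{1}{\pi^{k+nk}\beta^{k^2}}\int_{\max|W_j|\le\varrho\ell}\e^{-\|W\|_2^2}\,\delta_0(U^*U-\beta)\;\E\prod_{j=1}^k|J(w_j)|^2\;dU\,dN,
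\end{equation}
where $\delta_0(U^*U-\beta)=\prod_j\delta_0(|u_j|^2-\beta)\prod_{i<j}\delta_0(u_i^*u_j)$. This makes sense whether or not the $w_j$ are distinct.

\begin{prop}\label{KR}
The measure $\nu_k$ has a density $|\Delta|^2r_k$ with $(1-o(1))I_{1/(2\sqrt k)}\le r_k\le I_1$.
\end{prop}

\begin{proof}
Let $\mathcal H\subset\C^n$ have codimension $j-1$, and let $\mathsf B(w)$ be a holomorphic family of injective $n\times(j-1)$ matrices. Consider the square matrix $\cX(w)=(\mathsf B(w),X(w)|_{\mathcal H})$. Its null vectors can be normalised as $(c,v)$ with $|v|=1$.

The vector $\cX(w)(c,v)$ is Gaussian with covariance $\beta^{-1}$. At a zero, its real Jacobian with respect to $w$, $c$ and the directions of $\mathcal H$ orthogonal to $v$ equals $|\partial_w\det\cX|^2$. Apply the area formula to the projection $(Q,w,[c,v])\mapsto Q$ of the manifold $\{\cX(w)(c,v)=0\}$. This is the Kac--Rice formula: for measurable $\phi\ge0$,
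\begin{multline*}
 \E\sum_{\det\cX(w)=0}\phi(w,Q)=\frac{\beta^n}{\pi^{n+1}}\int\e^{-\beta|\mathsf B(w)c+M(w)v|^2}\delta_0(|v|^2-1)\\
 \times\E\big[|\partial_w\det\cX|^2\phi\ \big|\ \cX(w)(c,v)=0\big]\,dv\,dc\,dw .
\end{multline*}
By Sard's theorem the zeros are almost surely simple.

We use this for $j=1,\dots,k$, with $\mathcal H=(U^{(j-1)})^\perp$, $\mathsf B=\beta^{-1/2}B^{(j-1)}$, $v=\beta^{-1/2}u_j$ and $c=c_j$. Call the corresponding matrix $\cX_{j-1}$. The condition at step $j$ is $Qu_j=-\beta^{1/2}W_j$, and it leaves $Q$ Gaussian on $(U^{(j)})^\perp$. On $\cB$ it forces $|W_j|\le\ell$, so Lemma \ref{pair} gives the injectivity needed at the next step.

By \eqref{col}, $|\det\cX_{j-1}(w)|=|w-w_j|\,|\det\cX_j(w)|$. Hence the product of the $k$ Jacobians is
\[
 |\Delta|^2\prod_j|\det\cX_k(w_j)|^2=|\Delta|^2\beta^{-2k^2}\prod_j|J(w_j)|^2 .
\]
Furthermore $\beta^n\delta_0(|v|^2-1)dv=\beta^{2j-1}\delta_0(|u_j|^2-\beta)\prod_{i<j}\delta_0(u_i^*u_j)\,du_j$. We conclude that $r_k$ is given by \eqref{I} with $\varrho=1$, with the factor $1_\cB$ inserted in the expectation. There $Q=-\beta^{-1/2}WU^*+Q'$, with $Q'$ Gaussian on $U^\perp$. This proves the upper bound.

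If $\|W\|_2\le\ell/2$, then $Q\in\cB$ as soon as $\|Q'\|\le\ell/2$ and $\|Q'\|_2\le C_0/2h$. By Gaussian concentration this fails with probability at most $\e^{-c\ell^2}$. The polynomial $\prod_jJ(w_j)$ has degree at most $nk$. By Cauchy--Schwarz and hypercontractivity, the factor $1_\cB$ therefore changes the expectation by a relative amount at most $3^{nk}\e^{-c\ell^2/2}=o(1)$.
\end{proof}

The expectation in \eqref{I} will be computed by the following form of the duality for characteristic polynomials.

\begin{lem}\label{dual}
Let $\cN_1,\dots,\cN_k$ be square matrices of the same size. Let $\cL_j$ and $\iota$ be matrices of compatible sizes, let $Q$ be a standard complex Gaussian matrix, and let $\tau>0$. Then
\begin{multline*}
 \E\prod_j|\det(\cN_j+\tau^{-1/2}\cL_jQ\iota^*)|^2\\
 =\Big(\frac\tau\pi\Big)^{k^2}\int_{\C^{k\times k}}\e^{-\tau\|q\|_2^2}
 \det\begin{pmatrix}\bigoplus\cN_j&(q_{ij}\cL_i\cL_j^*)_{i,j}\\-q^*\otimes\iota\iota^*&\bigoplus\cN_j^*\end{pmatrix}dq .
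\end{multline*}
\end{lem}

\begin{proof}
Write the determinants and their conjugates as Berezin integrals in variables $\bar\chi_j,\chi_j$ and $\bar\phi_j,\phi_j$. Averaging over $Q$ produces the factor
\[
 \exp\Big(-\tau^{-1}\sum_{i,j}(\bar\chi_i\cL_i\cL_j^*\phi_j)(\bar\phi_j\iota\iota^*\chi_i)\Big).
\]
This is also the average of $\exp\sum_{i,j}(q_{ij}\bar\chi_i\cL_i\cL_j^*\phi_j-\bar q_{ij}\bar\phi_j\iota\iota^*\chi_i)$ over independent $q_{ij}\sim\cN_\C(0,\tau^{-1})$. Now perform the Berezin integral.
\end{proof}

\section{Harmonic approximation}\label{sH}

For $\eta>0$ and $M=M(w)$ put $G=(M^*M+\eta^2)^{-1}$, $\tilde G=(MM^*+\eta^2)^{-1}$, $F=MG$ and
\[
 \cD=\begin{pmatrix}\eta&-M^*\\M&\eta\end{pmatrix},\qquad
 \cG=\cD^{-1}=\begin{pmatrix}\eta G&F^*\\-F&\eta\tilde G\end{pmatrix}.
\]
We denote the four blocks of $\cG$ by $\cG^{ab}$. Note that $\cG^*\cG=G\oplus\tilde G$ and $F^*F=G-\eta^2G^2$.

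The model operator acts on $\cK=L^2(\R)\oplus L^2(\R)$ and is
\[
 A_\infty=(D_y-i\omega_+y)\oplus(D_y+i\omega_-y).
\]
In suitable Hermite bases of the two summands,
\[
 A_\infty\phi_j^+=\sqrt{2\omega_+j}\,\phi_{j-1}^+,\qquad A_\infty\phi_j^-=\sqrt{2\omega_-(j+1)}\,\phi_{j+1}^-,\qquad j\ge0.
\]
Translations in phase space show that $A_\infty-w$ is unitarily equivalent to $A_\infty$. Its singular values satisfy $0=t_0^\infty<t_1^\infty$ and $(t_j^\infty)^2=j/\gamma+\mO(1)$. A superscript $\infty$ marks the objects built from $A_\infty-w$ in place of $M(w)$.

\begin{prop}\label{harm}
There is an isometric embedding $L^2(S^1)\subset\cK$ such that, when operators are extended by zero,
\[
 \|\cG(w)-\cG^\infty(w)\|\le Ch^{1/2}\qquad\text{for }1\le\eta\le ch^{-1/2}.
\]
Moreover, $\Gamma\to0$ strongly on $\cK$.
\end{prop}

\begin{proof}
Cut $S^1$ at the critical points of $\Ima g$ into two arcs, containing $x_+$ and $x_-$. On each arc conjugate by $\exp(\frac ih\int_{x_\pm}^x\Rea(z_0-g))$ and put $x=x_\pm+h^{1/2}y$. This defines the embedding. On the arcs $A=A_\infty+\mO(h^{1/2}y^2)$, where the error is a multiplication operator.

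Let $\hat\cD$ and $\hat\cG$ be built from $A-w$. The real and imaginary parts of $A$ have a bounded commutator, and $|\Ima A|\asymp|y|$ on the arcs. Hence $|yu|\le C(|(A-w)u|+|u|)$. The same holds for $A^*$, $A_\infty$ and $A_\infty^*$. Thus $\hat\cG y$ and $y\cG^\infty$ are $\mO(1)$.

Let $\chi\in C^\infty(S^1)$ equal $1$ near $x_\pm$ and vanish near the cuts. Then
\[
 \hat\cG\chi-\chi\cG^\infty=\hat\cG(\chi\cD^\infty-\hat\cD\chi)\cG^\infty=\mO(h^{1/2}),
\]
because the middle factor is a multiplication by $\mO(h^{1/2}(1+y^2))$. Since $1-\chi=\mO(h^{1/2}|y|)$, we get $\hat\cG-\cG^\infty=\mO(h^{1/2})$.

By \eqref{ell}, the operators $\Pi'\hat\cG$, $\hat\cG\Pi'$ and $\Gamma\hat\cG$ are $\mO(h^{1/2})$. In particular $\Gamma\cG^\infty\to0$. As $\cG^\infty$ has dense range, $\Gamma\to0$ strongly.

Finally, $\cD$ is the Schur complement of the high frequency block of $\hat\cD-\eta\Pi'$. So
\[
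 \cG=\Pi(\hat\cD-\eta\Pi')^{-1}\Pi
 =\Pi\big(\hat\cG+\eta\hat\cG\Pi'(1-\eta\Pi'\hat\cG\Pi')^{-1}\Pi'\hat\cG\big)\Pi=\hat\cG+\mO(h^{1/2}).\qedhere
\]
\end{proof}

\begin{cor}\label{sv}
The following statements hold uniformly in $w$.
\begin{itemize}
\item[(a)] For each $j$, $t_j(w)\to t_j^\infty$. Moreover $t_j^2\ge cj$ for all $j$, and $t_j^2\le C(j+1)$ for $j\le c/h$.
\item[(b)] For $1\le\eta\le ch^{-1/2}$ and $p>2$, we have $\|\cG\|_p\le C_p\eta^{2/p-1}$ and $\|\cG-\cG^\infty\|_3\le Ch^{1/6}$.
\item[(c)] For $0\le\eta\le1$, we have $\sum_{j\ge1}(t_j(w)^2+\eta^2)^{-1}=\gamma\log h^{-1}+\mO(1)$. In particular \eqref{theta} holds.
\item[(d)] $\beta^{1/2}t_0(w)\to0$.
\end{itemize}
\end{cor}

\begin{proof}
Proposition \ref{harm} gives $|(t_j^2+1)^{-1/2}-((t_j^\infty)^2+1)^{-1/2}|\le Ch^{1/2}$ for $j<n$. Since $h^{1/2}\le C(j+1)^{-1/2}$, this proves (a), and hence the first bound in (b). The second bound follows from $s_j(\cG-\cG^\infty)\le C\min(h^{1/2},j^{-1/2})$.

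For $\eta=1$, replacing $t_j$ by $t_j^\infty$ in (c) costs $\mO(h^{1/2}\sum_{j\le n}j^{-1/2})=\mO(1)$. By (a), changing $\eta$ within $[0,1]$ also costs $\mO(1)$.

For (d), let $z=z_0+h^{1/2}w$ and $\varphi=\chi\exp(\frac ih\int_{x_+}^x(z-g))$. Here $\chi\in C_c^\infty((x_--2\pi,x_-))$ equals $1$ outside a small neighbourhood of the endpoints. Then $f=(A-w)\varphi$ satisfies $|f|\le\e^{-(S-2\epsilon_0/5)/h}|\varphi|$. By \eqref{ell}, $|\Pi\varphi|\ge|\varphi|/2$. Also
\[
 M(w)\Pi\varphi=\Pi f-A_{12}(A_{22}-w)^{-1}\Pi'f=\mO(|f|).
\]
Since $\beta^{1/2}\le\e^{(S-\epsilon_0)/h}$, the claim follows.
\end{proof}

\section{A priori estimates}\label{sA}

We fix $\varrho>0$ and choose $\eta$ according to the three cases of Theorem \ref{main}:
\[
 \text{(I)}\ \ \eta=\theta^{-1/2},\qquad\text{(II)}\ \ \eta=1,\qquad\text{(III)}\ \ \tr G(0)=\beta .
\]
In case (III) we have $\eta\to\infty$, because $\tr G(0)=\Lambda+\mO(1)$ for each fixed $\eta\ge1$. Also $h\eta^2\to0$, because $\beta\le n/\eta^2$. We put $\be=\eta+\eta^{-1}$. From now on $\cD$, $\cG$, $G$ and $F$ without argument are taken at $w=0$.

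\subsection{Gaussian form of the integral}

Let $\bB_j(w)=U^{(j)}\oplus B^{(j)}(w)$, a $2n\times2j$ matrix. The compression of $\cD(w)$ to $\bB_j(w)^\perp$ has the same form as $\cD(w)$, with $M(w)$ replaced by its compression $Y_j(w)$ from $(U^{(j)})^\perp$ to $B^{(j)}(w)^\perp$. Let $\cG_j(w)$ be its inverse, extended by zero, and define $G_j,\tilde G_j,F_j$ accordingly. Put
\[
 D_j(w)=\det(\bB_j^*\bB_j)\det(Y_j^*Y_j+\eta^2).
\]
The Schur complement formula gives, with everything evaluated at $w$,
\begin{equation}\label{schur}
 \cG_j=\cG-\cG\bB_j(\bB_j^*\cG\bB_j)^{-1}\bB_j^*\cG,\qquad D_j=D_0\det(\bB_j^*\cG\bB_j),
\end{equation}
as well as $D_j=D_{j-1}\det(\mathbf b^*\cG_{j-1}\mathbf b)$ for $\mathbf b=u_j\oplus b_j$. Whatever the columns are,
\begin{equation}\label{rank}
 \|\cG_j(w)\|\le1/\eta,\qquad\operatorname{rank}(\cG_j(w)-\cG(w))\le2k .
\end{equation}

Given the first $j-1$ columns, let $\E_j$ be the Gaussian law of $(u_j,c_j)\in(U^{(j-1)})^\perp\times\C^{j-1}$ with density proportional to $\exp(-|W_j|^2-\eta^2|u_j|^2)$. Integrating first over $c_j$, we find
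\[
 \pi^{-n}\int\e^{-|W_j|^2-\eta^2|u_j|^2}\prod_{i<j}\delta_0(u_i^*u_j)\,du_j\,dc_j=\frac1{D_{j-1}(w_j)} .
\]
Under $\E_j$, the vector $u_j$ has covariance $G_{j-1}(w_j)$ and $W_j$ has covariance $1-\eta^2\tilde G_{j-1}(w_j)$. Let $m$ be the finite measure obtained by composing the $k$ kernels
\begin{equation}\label{kernel}
 \E_j\big[\delta_0(|u_j|^2-\beta)\,1_{|W_j|\le\varrho\ell}\ \cdot\ \big].
\end{equation}

For $q\in\C^{k\times k}$ put $\mathbf M=\bigoplus_jM(w_j)$, $\bB=\bigoplus_j\bB_k(w_j)$ and
\[
 \cD(q)=\begin{pmatrix}q^*\otimes1&-\mathbf M^*\\\mathbf M&q\otimes1\end{pmatrix}.
\]
Let $\mathsf d(q)$ be the determinant of the compression of $\cD(q)$ to $\bB^\perp$, divided by its value at $q=\eta1_k$.

The quantity $|J(w)|^2$ equals $\det(\bB_k^*\bB_k)$ times the squared modulus of the determinant of the compression of $X(w)$ from $U^\perp$ to $B(w)^\perp$. So Lemma \ref{dual} with $\tau=\beta$ turns \eqref{I} into
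\begin{equation}\label{Im}
 I_\varrho=\pi^{-k-k^2}\int\Phi\prod_{j=1}^k\frac{D_k(w_j)}{D_{j-1}(w_j)}\,dm,\qquad
 \Phi=\int\e^{-\beta(\|q\|_2^2-k\eta^2)}\mathsf d(q)\,dq .
\end{equation}

\begin{lem}\label{traces}
In case (III), uniformly in $w$, in $j$ and in the columns,
\begin{gather*}
 \tr(\cG^{aa}\cG^{bc})=\gamma1_{b=c}+o(1),\qquad \eta\tr(G_j(w)\cG^{bc})=\gamma1_{b=c}+o(1),\\
 \tr G_j(w)=\beta+o(1/\eta),\qquad\eta^2\tr G_j(w)^2=\gamma+o(1).
\end{gather*}
\end{lem}

\begin{proof}
In the model, $G^\infty$ and $\tilde G^\infty$ are diagonal in the Hermite basis, and $F^\infty$ has zero diagonal. The first formula then follows from $\eta^2\sum_i(\eta^2+2\omega_\pm i)^{-2}\to1/(2\omega_\pm)$. Since $\cG^{aa}=\eta(\cG^*\cG)^{aa}$, H\"older's inequality and Corollary \ref{sv}(b) show that passing from $\cG^\infty$ to $\cG$ costs $\mO(\eta\,h^{1/6}\eta^{-2/3})=o(1)$.

The operator $\cV=\cD(w)-\cD$ is bounded. The resolvent identity and \eqref{rank} give $\|G_j(w)-G\|_{3/2}\le C\eta^{-5/3}$, which yields the second and fourth formulas.

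Finally,
\[
 2\eta\tr G(w)=\tr\cG(w)=2\eta\beta-\tr(\cG^2\cV)+\mO(\|\cG\|_3^3).
\]
Up to a term bounded in $S_1$, the operator $\cV$ is off-diagonal with scalar blocks. So $\tr(\cG^2\cV)=o(1)$ by the first formula. Passing from $G(w)$ to $G_j(w)$ changes the trace by $\mO(\eta^{-2})$.
\end{proof}

\subsection{Moments}

For functions of the columns, write $\mathsf X\prec\mathsf Y$ if $\int|\mathsf X/\mathsf Y|^p\,dm\le C_p\be^{2k}$ for every $p\ge1$. By H\"older's inequality this relation is transitive and is compatible with sums and products.

\begin{lem}\label{mom}
Each kernel \eqref{kernel} has mass $\mO(\be^2)$. Removing the factor $1_{|W_j|\le\varrho\ell}$ changes this mass by $\mO(\be^2h^\infty)$.

Let $x$ be $u_j$ or $W_j$, and let $\mathsf C$ be its covariance under $\E_j$. If the matrix $L$ depends only on the first $j-1$ columns, then
\[
 |Lx|\prec\|L\mathsf C^{1/2}\|_2,\qquad x^*Lx-\tr(L\mathsf C)\prec\|\mathsf C^{1/2}L\mathsf C^{1/2}\|_2 .
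\]
Moreover $\sup_w\|B(w)+U\|\prec1/\eta$.
\end{lem}

\begin{proof}
By \eqref{rank} and Corollary \ref{sv}(a), the largest eigenvalue $\lambda$ of $G_{j-1}(w_j)$ is at least $c\be^{-2}$. Let $\zeta$ be the normalised coordinate of $u_j$ along a corresponding eigenvector. Integration over $|\zeta|$ replaces the Dirac mass by at most $\lambda^{-1}\e^{-|\zeta|^2}$, evaluated at the value of $|\zeta|$ that the constraint imposes.

For a polynomial $\mathsf P$ of bounded degree, $\sup_\zeta\e^{-|\zeta|^2}|\mathsf P|$ is at most a constant times the Gaussian $L^2$ norm of $\mathsf P$ in $\zeta$. Therefore
\[
 \E_j\big[\delta_0(|u_j|^2-\beta)|\mathsf P|\big]\le C\be^2(\E_j|\mathsf P|^2)^{1/2}.
\]
Taking $\mathsf P=1$ gives the bound on the mass. Taking powers of the forms in question and using hypercontractivity gives the two relations.

The same bound applies to powers of $|W_j|^2-\E_j|W_j|^2$, which has variance at most $n$. Since $\E_j|W_j|^2\le n=o(\ell^2)$, this proves the statement on the indicator. The last assertion follows from Lemma \ref{pair} and $\|\Gamma G_{j-1}^{1/2}\|_2\le C/\eta$.
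\end{proof}

\subsection{The integral over $q$}

\begin{lem}\label{dom}
Let $H=q^*q$. Uniformly in the columns,
\[
 \e^{-\beta(\|q\|_2^2-k\eta^2)}|\mathsf d(q)|\le
 \begin{cases}C\exp(-c\|H\|/\eta^2)&\text{in cases (I) and (II)},\\ C\exp(-c\|H-\eta^2\|/\eta)&\text{in case (III)}.\end{cases}
\]
\end{lem}

\begin{proof}
Apply Fischer's inequality to the compression of $\cD(q)$ multiplied by its adjoint. A compression $q'$ of $q\otimes1$ has $q'q'^*$ bounded above by the compression of $qq^*\otimes1$. So we obtain
\[
 |\mathsf d(q)|^2\le\det(1+L)\det(1+\tilde L),\qquad L=\mathbf G^{1/2}\big((H-\eta^2)\otimes1\big)\mathbf G^{1/2}\ge-1 .
\]
Here $\mathbf G=\bigoplus G_k(w_j)$, and $\tilde L$ is defined in the same way from $qq^*$ and $\tilde G_k$. We estimate $\det(1+L)$; the other factor is treated identically.

\emph{Cases (I) and (II).} Let $\tau_j$ be the trace of $G_k(w_j)$ with its $p$ largest eigenvalues omitted. Split off the corresponding eigenvectors. Fischer's inequality and $\det(1+\cdot)\le\exp\tr$ give
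\[
 \det(1+L)\le(1+\|H\|/\eta^2)^{pk}\exp\sum_j(H_{jj}-\eta^2)\tau_j .
\]
By \eqref{rank} the eigenvalues of $G_k(w_j)$ and $G(w_j)$ interlace with a shift of at most $2k$. So for fixed $p>2k$, Corollary \ref{sv} gives $\tau_j=\beta-\theta+\mO(1)$. In case (II) we can also make $\tau_j\le\beta-1$ by taking $p$ large, because $\sum_i(1+(t_i^\infty)^2)^{-1}$ diverges. In both cases $-C\le\eta^2(\tau_j-\beta)\le-c$, and the claim follows.

\emph{Case (III).} Write $H=\eta^2+\eta\mathsf y$. We have
\[
 \log\det(1+L)\le\tr L-c\sum_i\min\big(s_i(L)^2,s_i(L)\big),
\]
and $\tr L=\beta\tr(H-\eta^2)+o(1)\|\mathsf y\|$ by Lemma \ref{traces}.

The blocks of $L$ are $\eta\,\mathsf y_{ab}G_k(w_a)^{1/2}G_k(w_b)^{1/2}$. Up to an operator of bounded rank, $G_k(w_a)G_k(w_b)$ equals $G^2+\mO(\eta^{-5})$. By Corollary \ref{sv}(a) it therefore has at least $\eta^2$ singular values larger than $c\eta^{-4}$. Since $\|G_k\|\le\eta^{-2}$, the product of the square roots has at least $\eta^2$ singular values larger than $c\eta^{-2}$.

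Choose the block with the largest $|\mathsf y_{ab}|$. It shows that $s_i(L)\ge c\|\mathsf y\|/\eta$ for $i\le\eta^2$. The sum above is then at least $c\min(\|\mathsf y\|^2,\eta\|\mathsf y\|)$, which proves the claim.
\end{proof}

\begin{cor}\label{neg}
The integrand of \eqref{Im} is $\prec\be^C$. In case (II) it is therefore bounded in $L^2(m)$. In cases (I) and (III), a set of $m$-measure $\mO(\be^{-\infty})$ contributes $o(1)$ to $I_\varrho$.
\end{cor}

\begin{proof}
Lemma \ref{dom} gives $|\Phi|\le C\be^{k^2}$. The remaining factor is a product of the $2\times2$ determinants $\det(\mathbf b^*\cG_{l-1}(w_j)\mathbf b)$, where $\mathbf b=u_l\oplus b_l(w_j)$ and $l\ge j$. The matrix $\cG_{l-1}(w_j)$ depends only on the first $l-1$ columns. Both it and $G_{l-1}(w_l)^{1/2}$ are $\mO(\be)$ in $S_3$. Hence the entries are $\prec\be^3$ by Lemma \ref{mom}. The last statement follows from Cauchy--Schwarz.
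\end{proof}

We call a set of $m$-measure $\mO(\be^{-\infty})$ \emph{negligible}. In cases (I) and (III), if $\mathsf X\prec1$ and $\epsilon>0$, then $\{|\mathsf X|>\be^\epsilon\}$ is negligible.

\section{Asymptotic regimes of the integral}\label{sR}

In this section $h\to0$ along a sequence for which $(w_1,\dots,w_k)$ converges. We use the identity
\[
 \det(1+L)={\det}_3(1+L)\exp(\tr L-\tfrac12\tr L^2).
\]
The function ${\det}_3$ is continuous on $S_3$, and ${\det}_3(1+L)=1+\mO(\|L\|_3^3)$ for small $L$ \cite{Si}.

\subsection{The Ginibre regime}

\begin{prop}\label{pIII}
In case (III), $I_\varrho=r_k^{\Gin}+o(1)$.
\end{prop}

\begin{proof}
\emph{Step 1: the mass of $m$.} Under $\E_j$ we have $|u_j|^2=\sum\lambda_i|\zeta_i|^2$, with independent standard Gaussians $\zeta_i$ and $0\le\lambda_i\le\eta^{-2}$. By Lemma \ref{traces}, the characteristic function of $\eta(|u_j|^2-\beta)$ tends to $\e^{-\gamma s^2/2}$. Its modulus is $\prod(1+s^2\eta^2\lambda_i^2)^{-1/2}\le(1+cs^2)^{-1}$.

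Fourier inversion and Lemma \ref{mom} show that each kernel has mass $\eta(2\pi\gamma)^{-1/2}(1+o(1))$, uniformly in the earlier columns. Hence $m$ has total mass
\begin{equation}\label{mass}
 \eta^k(2\pi\gamma)^{-k/2}(1+o(1)).
\end{equation}

\emph{Step 2: the Gram matrices.} Use Lemma \ref{mom} and Corollary \ref{sv}(b) with $p=4$ and $p=6$. They give
\[
 |\cG^{ab}u_j|\prec\eta^{-1},\qquad u_i^*\cG^{ab}u_j-1_{i=j}\tr\big(\cG^{ab}G_{j-1}(w_j)\big)\prec\eta^{-2}.
\]
Put $\mathbf U=U\oplus(-U)$. By Lemma \ref{traces}, outside a negligible set,
\begin{equation}\label{gram}
 \mathbf U^*\cG\mathbf U=\eta^{-1}(\gamma1_{2k}+o(1)),\qquad
 \|\cG\mathbf U\|+\|\cG^*\mathbf U\|+\sup_w\|\bB_k(w)-\mathbf U\|\le\eta^{-2/3}.
\end{equation}
We work on this set. The first formula remains true if $\mathbf U$ is replaced by $\bB_k(w)$ and $\cG$ by any operator of the form $\cG+\cG\,\mO(1)\,\cG$, such as $\cG(w)$. So \eqref{schur} yields
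\begin{equation}\label{ratio}
 \prod_j\frac{D_k(w_j)}{D_{j-1}(w_j)}=(\gamma/\eta)^{k(k+1)}(1+o(1)).
\end{equation}

\emph{Step 3: the function $\mathsf d(q)$.} Write $q=\mathsf U(\eta+\mathsf h)$, with $\mathsf U$ unitary and $\mathsf h$ Hermitian and bounded. Then
\[
 \cD(q)=\diag(1,\mathsf U)\,(1_k\otimes\cD+\cV)\,\diag(\mathsf U^*,1),\qquad
 \cV=\begin{pmatrix}\mathsf h&Z^*\\-\mathsf U^*Z\mathsf U&\mathsf h\end{pmatrix}\otimes1+\cV',
\]
where $\|\cV'\|_1=\mO(1)$. The determinant of the compression of $\cD(q)$ is
\[
 \det\cD(q)\,\det(\bB^*\cD(q)^{-1}\bB)/\det(\bB^*\bB).
\]
The matrix $1_k\otimes\mathbf U$ intertwines the rotations by $\mathsf U$. So \eqref{gram} shows that the second factor is $(\gamma/\eta)^{2k^2}(1+o(1))$, for $q$ as well as for $\eta1_k$. Hence $\mathsf d(q)=(1+o(1))\det\cD(q)/\det\cD(\eta1_k)$.

We expand $\det(1+(1_k\otimes\cG)\cV)$. The factor ${\det}_3$ is $1+\mO(1/\eta)$, and $\cV'$ contributes $\mO(1/\eta)$ to the traces. In the remaining traces we use Lemma \ref{traces} and $\tr F^*F=\beta-\gamma+o(1)$. The terms that mix $\mathsf h$ with $Z$ or $Z^*$ are $o(1)$. The terms that contain only $Z$, or only $Z^*$, do not depend on $q$. What is left is
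\[
 2\eta\beta\tr\mathsf h+(\beta-2\gamma)\tr\mathsf h^2+\gamma\tr(Z^*\mathsf U^*Z\mathsf U)+o(1).
\]
Now $\|q\|_2^2-k\eta^2=2\eta\tr\mathsf h+\tr\mathsf h^2$, and $q^*q=\eta^2+\eta\mathsf y$ with $\mathsf y=2\mathsf h+o(1)$. Therefore, uniformly for bounded $\mathsf y$,
\[
 \e^{-\beta(\|q\|_2^2-k\eta^2)}\mathsf d(q)=\exp\Big(-\frac\gamma2\tr\mathsf y^2+\gamma\tr(Z^*\mathsf U^*Z\mathsf U-Z^*Z)\Big)+o(1).
\]

\emph{Step 4: integration.} Let $\mathsf c_k=\prod_{j<k}j!$, and let $d\mathsf U$ be the Haar probability measure. Then $dq=\pi^{k(k+1)/2}\mathsf c_k^{-1}\eta^{k^2}d\mathsf y\,d\mathsf U$. Moreover
\begin{gather*}
 \int\e^{-\frac\gamma2\tr\mathsf y^2}d\mathsf y=\Big(\frac{2\pi}\gamma\Big)^{k/2}\Big(\frac\pi\gamma\Big)^{k(k-1)/2},\\
 \int\e^{\gamma\tr(Z^*\mathsf U^*Z\mathsf U)}d\mathsf U=\frac{\mathsf c_k\det(\e^{\gamma w_i\bar w_j})}{\gamma^{k(k-1)/2}|\Delta|^2}.
\end{gather*}
The second identity is the Harish-Chandra--Itzykson--Zuber formula, extended to the diagonals by continuity. Lemma \ref{dom} justifies dominated convergence, so
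\[
 \Phi=(\pi\eta/\gamma)^{k^2}(2\pi\gamma)^{k/2}(\pi/\gamma)^k\big(r_k^{\Gin}+o(1)\big).
\]
Insert this, \eqref{mass} and \eqref{ratio} into \eqref{Im}, and use Corollary \ref{neg}. All prefactors cancel.
\end{proof}

\subsection{The critical window}

\begin{prop}\label{pII}
In case (II), $I_\varrho$ has a finite limit. It depends only on $\theta_*$, on $\omega_\pm$ and on the limit of $(w_1,\dots,w_k)$.
\end{prop}

\begin{proof}
Here $\eta=1$. Every limit below is expressed in terms of $A_\infty$, $\theta_*$ and the limiting points.

By Corollary \ref{sv}, $\cG(w_l)$ converges in $S_3$. The difference $\cG(w_l)-\cG$ converges in norm, and its singular values are $\mO(1/i)$ by the resolvent identity. So it converges in $S_{3/2}$. Since $G\oplus\tilde G=\cG^*\cG$, it follows that $G(w_l)-G$ converges in $S_1$. Finally, by Corollary \ref{sv}(a),
\[
 \tr G-\beta\longrightarrow1-\sum_{i\ge1}\frac1{(t_i^\infty)^2(1+(t_i^\infty)^2)}-\theta_* .
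\]

\emph{Step 1: states.} The \emph{state} of the first $j$ columns is the finite family consisting of the vectors $\cG^{ab}(w_l)u_i\in\cK$, the numbers $u_i^*\cG^{ab}(w_l)u_{i'}$ and the numbers $|\Gamma u_i|$. Here $i,i'\le j$ and $l\le k$.

If a sequence of states converges, then the limiting vectors are the images under $\cG^\infty$ of elements $u_i^\infty$ of the dual of the domain of $A_\infty$. We call the sequence \emph{regular} if these elements are linearly independent and $|\Gamma u_i|\to0$.

Along a regular sequence, Lemma \ref{pair} shows that $\cG\bB_j$, $\cG^*\bB_j$ and $\bB_j^*\cG\bB_j$ converge at each $w_l$. The real part of the last matrix is $(\cG\bB_j)^*\cG\bB_j$, whose limit is positive definite. By \eqref{schur}, the finite rank operator $\cG_j(w_l)-\cG(w_l)$ therefore converges in $S_1$. Consequently:
\begin{equation}\label{conv}
\begin{gathered}
 \cG_j(w_l)\text{ converges in }S_3,\qquad\cG_j(w_l)-\cG\text{ converges in }S_{3/2},\\
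 \tr G_j(w_l)-\beta\text{ converges}.
\end{gathered}
\end{equation}

\emph{Step 2: the kernels.} Suppose that the states of the first $j-1$ columns form a regular sequence, and put $\mathsf C=G_{j-1}(w_j)$. By \eqref{conv}, $\mathsf C^{1/2}$ converges in $S_3$. Along a subsequence, the largest eigenvalue $\lambda$ of $\mathsf C$ and a corresponding unit eigenvector $\varphi$ converge. Under $\E_j$ we can write
\[
 u_j=u^\circ+\lambda^{1/2}\zeta\varphi,\qquad u^\circ=(\mathsf C^{1/2}-\lambda^{1/2}\varphi\varphi^*)\xi,
\]
where $\xi$ is a fixed white noise on $\cK$ and $\zeta$ is an independent standard Gaussian.

By H\"older's inequality, $\cG^{ab}(w_l)\mathsf C^{1/2}$ converges in $S_2$ and $\mathsf C^{1/2}\cG^{ab}(w_l)\mathsf C^{1/2}$ converges in $S_1$. Also $\Gamma\mathsf C^{1/2}\to0$ in $S_2$, since $\Gamma$ is bounded in $S_1$ and tends to zero strongly. So the entries of the state that involve $u^\circ$ converge in $L^2$. The same is true of $\beta-|u^\circ|^2$, because $\mathsf C$ converges in $S_2$ and $\tr\mathsf C-\beta$ converges. The limit of $\beta-|u^\circ|^2$ has no atoms.

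By Lemma \ref{mom} we may ignore the indicator in \eqref{kernel}. The kernel then sets $\lambda|\zeta|^2=\beta-|u^\circ|^2$, gives $\zeta$ a uniform phase, and inserts the bounded weight $\lambda^{-1}\e^{-|\zeta|^2}1_{|u^\circ|^2<\beta}$. Hence it converges weakly as a measure on states.

The limit is the value at $s=0$ of the weakly continuous disintegration of the limiting Gaussian law with respect to $s=\lim(|u_j|^2-\beta)$. So it does not depend on $\varphi$ or on the subsequence. The limiting covariance of $u^\circ$ has infinite rank, so $u_j^\infty$ is almost surely linearly independent of the earlier columns.

The kernels have bounded mass. By induction on $j$ and the extended continuous mapping theorem, the image of $m$ on states converges weakly. The limit is carried by limits of regular sequences.

\emph{Step 3: the integrand.} Along a regular sequence the ratios $D_k(w_j)/D_{j-1}(w_j)$ converge, by \eqref{schur}. Next, $\mathsf d(q)=\det(1+L)$, where
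\[
 L=\Big(\bigoplus_j\cG_k(w_j)\Big)\diag(q^*-1,q-1)
\]
converges in $S_3$. By \eqref{conv},
\[
 \tr L=\sum_j2\Rea(q_{jj}-1)\tr G_k(w_j)=2\beta\Rea\tr(q-1)+\text{a convergent term}.
\]
The diagonal blocks of $\cG_k(w_j)$ converge in $S_2$. So, up to a convergent term,
\[
 -\tfrac12\tr L^2=\sum_{i,j}|(q-1)_{ij}|^2\tr\big(F_k(w_i)F_k(w_j)^*\big).
\]
By \eqref{conv} and H\"older's inequality, each of these traces differs by a convergent term from $\tr FF^*=\tr G-\tr G^2$, and hence from $\beta$.

The divergent parts add up to $\beta(\|q\|_2^2-k)$. So the integrand defining $\Phi$ converges for each $q$, and $\Phi$ converges by Lemma \ref{dom}. The integrand of \eqref{Im} is bounded in $L^2(m)$ by Corollary \ref{neg}. Together with Step 2 this proves the proposition.
\end{proof}

\subsection{A Grushin problem and the GAF regime}

Let $e_0$ and $f_0$ be right and left unit singular vectors of $M(0)$ for $t_0(0)$. By Proposition \ref{harm} we can choose their phases so that $e_0\to\phi_0^+$ and $f_0\to\phi_0^-$.

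\begin{lem}\label{gru}
The matrix $\cP(w)$ below is invertible for $|w|\le R+2$. Write
\[
 \cP(w)=\begin{pmatrix}M(w)&f_0\\e_0^*&0\end{pmatrix},\qquad
 \cP(w)^{-1}=\begin{pmatrix}E(w)&e(w)\\f(w)&-\mu(w)\end{pmatrix},
\]
and put $E_0=E(0)$, $E_1(w)=E(w)-E_0$. Then, uniformly in $w$:
\begin{itemize}
\item[(a)] $E$, $e$ and $f$ converge in norm to the corresponding objects for $A_\infty-w$, and
\[
 e^\infty(w)=\sum_j\frac{w^j\phi_j^+}{\sqrt{(2\omega_+)^jj!}},\qquad f^\infty(w)=\sum_j\frac{w^j(\phi_j^-)^*}{\sqrt{(2\omega_-)^jj!}};
\]
\item[(b)] $E(w)=E_0\,\mO(1)$, $e(w)=e_0+E_0\,\mO(1)$, $s_i(E)\le Ci^{-1/2}$ and $s_i(E_1)\le C/i$;
\item[(c)] $\|E_0\|_2^2=\Lambda$, $\tr E(w)E(w')^*=\Lambda+\mO(1)$ and $\beta^{1/2}\mu(w)\to0$.
\end{itemize}
\end{lem}

\begin{proof}
The matrix $\cP(0)$ is invertible, and $E_0$ has the singular values $t_j(0)^{-1}$, $j\ge1$, and $0$. With $\eta=1$ we have $E_0=(1-G)^{-1}(1-e_0e_0^*)F^*$, the inverse being taken on $e_0^\perp$. So $E_0\to E_0^\infty$ in norm.

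Let $M_1=M(w)-M(0)$. Since $\Gamma\to0$ strongly and $E_0^\infty$ is compact, $M_1E_0\to-wE_0^\infty$ in norm and $M_1e_0\to-w\phi_0^+$. The operator $E_0^\infty$ is a sum of two compact weighted shifts, so it is quasinilpotent. Hence $1+M_1E_0$ has a bounded inverse, and
\[
 E=E_0(1+M_1E_0)^{-1},\quad f=f_0^*(1+M_1E_0)^{-1},\quad e=e_0-EM_1e_0,\quad E_1=-EM_1E_0 .
\]
This gives (a), (b) and the first two claims in (c).

Let $\varphi$ be a unit vector with $|M(w)\varphi|=t_0(w)$. The identity $EM+ee_0^*=1$ gives $|e_0^*\varphi|\ge c$. Then $fM=\mu e_0^*$ gives $|\mu|\le Ct_0(w)$, and Corollary \ref{sv}(d) applies.
\end{proof}

\begin{prop}\label{pI}
In case (I), $I_\varrho$ has a finite limit. It depends only on $\omega_\pm$ and on the limit of $(w_1,\dots,w_k)$.
\end{prop}

\begin{proof}
\emph{Step 1: new variables.} Write $W=\Xi+f_0s$ with $f_0^*\Xi=0$, and $e_0^*U=\theta^{1/2}a$. Here $s$ and $a$ are row vectors in $\C^k$. By \eqref{col}, for fixed $N$ the map $U\mapsto(\Xi,\theta^{1/2}a)$ is linear and block triangular, with real Jacobian $\prod_j|\det\cP(w_j)|^2$.

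Apply $E(w)$ and $f(w)$ to \eqref{BW}. Using $Ef_0=0$ and $ff_0=1$, we get
\begin{equation}\label{par}
\begin{aligned}
 U&=E_0\Xi+\Rem(\theta^{1/2}ea+E_1\Xi),&\qquad EB&=-\Quo(\theta^{1/2}ea+E_1\Xi),\\
 s&=\Rem(\theta^{1/2}\mu a-f\Xi),& fB&=\Quo(\theta^{1/2}\mu a-f\Xi).
\end{aligned}
\end{equation}
Let $\E_\Xi$ be the standard Gaussian expectation on $(f_0^\perp)^k$. Then \eqref{I} becomes
\begin{equation}\label{Ig}
 I_\varrho=\frac{\theta^{k-k^2}}{\pi^{2k}\beta^{k^2}}\,\E_\Xi\int_{\max|W_j|\le\varrho\ell}\e^{-|s|^2}\,
 \delta_0\Big(\frac{U^*U-\beta}\theta\Big)\,\E\prod_j\Big|\frac{J(w_j)}{\det\cP(w_j)}\Big|^2\,da\,dN .
\end{equation}

Call $\Xi$ \emph{good} if the following four quantities are at most $\theta^{1/10}$ for all $|w|\le R+1$:
\[
 \|(E_0\Xi)^*E_0\Xi-\Lambda1_k\|,\qquad\|E_0^*E_0\Xi\|,\qquad\|E_1(w)\Xi\|,\qquad\|(E_0\Xi)^*E_1(w)\Xi\| .
\]
They do not change if $\Xi$ is replaced by $W$. By Lemma \ref{gru}(b), $E_0^*E_0$ and $E_1$ are bounded in $S_2$, and $E_0^*E_1$ is bounded in $S_1$. By \eqref{rank} and Corollary \ref{sv}(a), the eigenvalues of $\eta^2\tilde G_{j-1}$ are $\mO(1/i)$, so $\tr(E_0^*E_0\,\eta^2\tilde G_{j-1})=\mO(1)$.

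Lemma \ref{mom} now shows that the four quantities are $\prec1$. The supremum over $w$ is handled by Cauchy's formula on a larger circle. By Corollary \ref{neg} we may restrict \eqref{Ig} to good $\Xi$. The same moment bounds hold under $\E_\Xi$, so good $\Xi$ have probability tending to $1$. The estimates below are uniform in good $\Xi$.

\emph{Step 2: the constraint.} Let $V=V(a,T)=\Rem(e^\infty a)$. Since $(A_\infty-w)e^\infty(w)=0$, we have $A_\infty V=VT$ and $(\phi_0^+)^*V=a$. Applying $E^\infty(w)$ to the first relation gives
\begin{equation}\label{V}
 e^\infty(w)a=E^\infty(w)V(w-T)+V .
\end{equation}
Recall that $\beta=\Lambda+\theta$. By \eqref{div}, \eqref{par} and Lemma \ref{gru},
\begin{equation}\label{con}
 \theta^{-1}(U^*U-\beta)=V^*V-1+o(1),
\end{equation}
locally uniformly in $(a,N)$. Both sides are polynomials of bounded degree in $(a,N)$ and their conjugates, so their coefficients differ by $o(1)$.

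We solve the constraint one column at a time. Suppose that the first $j-1$ columns of $(a,N)$ are bounded and that $V^{(j-1)}$ is isometric up to $o(1)$. By \eqref{V}, the $j$-th column of $V$ is
\[
 v_j=a_je^\infty(w_j)+E^\infty(w_j)V^{(j-1)}c_j .
\]
The linear map $(a_j,c_j)\mapsto v_j$ is injective, because $(\phi_0^+)^*v_j=a_j$ and $(A_\infty-w_j)v_j=V^{(j-1)}c_j$. By compactness its left inverse is uniformly bounded. By \eqref{V}, its $j$-dimensional range contains $\ran V^{(j-1)}$.

So the equations $(V^{(j-1)})^*v_j=0$ and $|v_j|^2=1$ cut out a circle in the variables $(a_j,c_j)$, transversally. The exact equations consist of $j-1$ complex affine equations and one Hermitian quadratic equation in $(a_j,c_j)$. By \eqref{con} their coefficients differ from those of the model equations by $o(1)$. Hence their full solution set is a nearby circle, and the measures induced on the two circles are close.

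By induction on $j$, the measure $\delta_0(\theta^{-1}(U^*U-\beta))\,da\,dN$ has uniformly bounded support. It converges weakly to the finite measure $\delta_0(V^*V-1)\,da\,dN$, taken at the limiting points $w_j$.

\emph{Step 3: the determinants.} Let $\tau=\beta/\theta$, $\hat U=\theta^{-1/2}U$ and
\[
 \mathsf Y=(-e,\ \theta^{-1/2}EB),\qquad\mathsf m=(\theta^{1/2}\mu,\ fB).
\]
Enlarge the matrix defining $J$ by a row $(e_0^*,-1,0)$ and the corresponding column, and multiply its first two block rows by $\cP^{-1}$. After rescaling rows and columns we obtain
\[
 \frac{J}{\det\cP}=\pm\theta^{k-1/2}\det\begin{pmatrix}1+\beta^{-1/2}EQ&\mathsf Y\\\tau^{-1/2}fQ&\mathsf m\\\hat U^*&0\end{pmatrix}.
\]
Subtract $\hat U^*$ times the first block row from the last. The matrix becomes $\cN+\tau^{-1/2}\cL Q\iota^*$, where $\iota$ is the inclusion of the first $n$ coordinates and
\[
 \cN=\begin{pmatrix}1&\mathsf Y\\0&\mathsf m\\0&-\hat U^*\mathsf Y\end{pmatrix},\qquad
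 \cL=\begin{pmatrix}\theta^{-1/2}E\\f\\-\theta^{-1/2}\hat U^*E\end{pmatrix}.
\]
For good $\Xi$ and bounded $(a,N)$, \eqref{par} and Lemma \ref{gru} give
\begin{equation}\label{lim}
\begin{gathered}
 \mathsf Y=-(e^\infty,E^\infty V)+o(1),\qquad\hat U^*\mathsf Y=V^*\mathsf Y+o(1),\qquad\hat U^*E=\mO(1),\\
 \mathsf m=(0,-\Quo(f\Xi))+o(1),\qquad s=-\Rem(f\Xi)+o(1).
\end{gathered}
\end{equation}
In particular $\cL=\cL^0+o(1)$ in norm, where $\cL^0$ has the block rows $0,f,0$. An index $j$ will denote evaluation at $w_j$. We claim that
\begin{equation}\label{claim}
 \tau^{-k^2}\,\E\prod_j|\det(\cN_j+\tau^{-1/2}\cL_jQ\iota^*)|^2=\mathcal F+o(1)\,\Big(1+\max_j|\mathsf m_j|\Big)^{2k},
\end{equation}
where
\[
 \mathcal F=\E\prod_j|\det(\cN_j+\cL_j^0Q\iota^*)|^2
 =\E\prod_j\left|\det\begin{pmatrix}\mathsf m_j-f_jQ\mathsf Y_j\\\hat U^*\mathsf Y_j\end{pmatrix}\right|^2 .
\]
Both expectations in \eqref{claim} are polynomials of degree at most $2k$ in the $\mathsf m_j$ and their conjugates. So it suffices to prove \eqref{claim} for bounded $\mathsf m_j$.

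Apply Lemma \ref{dual} to both expectations, and put $\mathbf E=\bigoplus E(w_j)$. For the first expectation, the matrix in that lemma has the principal block
\[
 \begin{pmatrix}1&\theta^{-1}\mathbf Eq\mathbf E^*\\-q^*&1\end{pmatrix},
\]
bordered by $2k(k+1)$ rows and columns. The determinant of this block is $\det(1+L)$, with $L=\theta^{-1}q^*\mathbf Eq\mathbf E^*$. By Lemma \ref{gru},
\[
 \tr L=(\tau-1+o(1))\|q\|_2^2,\qquad\|L\|_1\le(\tau-1+o(1))\|q\|_2^2,\qquad\|L\|_2=o(1)\|q\|_2^2 .
\]
Fix $q$. Then $\e^{-\tau\|q\|_2^2}\det(1+L)\to\e^{-\|q\|_2^2}$. The inverse of the principal block and the border are bounded, and they differ by $o(1)$ from those obtained with $\cL^0$. So the two integrands differ by $o(1)$ for each $q$.

To dominate them, note that block row and column operations reduce the whole matrix to $1+L+L'$, where $L$ is extended by zero, $L'$ has bounded rank and $\|L'\|\le C(1+\|q\|)^C$. By Weyl's inequalities, its determinant is at most $C(1+\|q\|)^C\e^{\|L\|_1}$ in modulus. Thus both integrands are at most $C(1+\|q\|)^C\e^{-\|q\|_2^2/2}$. This proves \eqref{claim}.

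\emph{Step 4: conclusion.} Inserting \eqref{claim} into \eqref{Ig} produces the factor $\theta^{2k^2-k}\tau^{k^2}$, which cancels $\theta^{k-k^2}\beta^{-k^2}$ exactly. Under $\E_\Xi$, the Gaussian holomorphic function $f(\cdot)\Xi$ converges in law, and its supremum has bounded moments. The restriction $\max|W_j|\le\varrho\ell$ holds with probability tending to $1$, since $n=o(\ell^2)$ and $s$ is tight.

The quantity $\mathcal F$ is a fixed polynomial in the entries of $\mathsf m_j$, $\hat U^*\mathsf Y_j$, $\mathsf Y_i^*\mathsf Y_j$, $f_if_j^*$ and their conjugates. By \eqref{lim} and Step 2,
\[
 I_\varrho\longrightarrow\pi^{-2k}\,\E_\Xi\int\e^{-|\Rem(f^\infty\Xi)|^2}\,\mathcal F^\infty\,\delta_0(V^*V-1)\,da\,dN .
\]
Here the columns of $\Xi$ are independent white noises on $(\phi_0^-)^\perp$, and $\mathcal F^\infty$ is $\mathcal F$ evaluated at the limits in \eqref{lim}. This expression involves only $A_\infty$ and the limiting points.
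\end{proof}

\section{Proof of the main results}\label{sP}

\begin{proof}[Proof of Theorem \ref{main}]
The limits in Propositions \ref{pIII}, \ref{pII} and \ref{pI} do not depend on $\varrho$. By Proposition \ref{KR}, $r_k$ has the same limits. These hold along every convergent sequence of points $(w_1,\dots,w_k)$. Hence the convergence is locally uniform and the limits are continuous. This proves (II) and (III).

In case (I) the limit does not depend on the sequence $\delta$, so we may identify it by taking $\delta=h^3$. We argue as in \cite{NV}. Now $\beta=h^{-5}$, and $\|Q\|\le C_0/h$ on $\cB$. By Lemma \ref{gru}, the rescaled eigenvalues are the zeros of
\[
 \beta^{1/2}\mu+fQ(1+\beta^{-1/2}EQ)^{-1}e=f(w)Qe(w)+o(1).
\]
The function $f(w)Qe(w)$ is Gaussian and holomorphic. By Lemma \ref{gru}(a), its covariance tends to
\[
 \e^{w\overline{w'}/2\omega_+}\,\e^{w\overline{w'}/2\omega_-}=\e^{\gamma w\overline{w'}}.
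\]
By Hurwitz's theorem the zeros converge in law to those of the GAF. Every $r_k$ is locally bounded, uniformly in $h$, so the number of points in a compact set has bounded moments of all orders. Therefore $\nu_k$ converges to the $k$-point measure of the GAF zeros, which proves (I).

Finally, let $\theta_l\to\theta_*\in[-\infty,+\infty]$ with $\theta_l\in\R$. By (II) we can choose $(h_l,\delta_l)$ satisfying Hypothesis \ref{hyp}, with $h_l\to0$ and $\theta=\theta_l$, such that $|r_k-r_k^{\theta_l}|\le1/l$ on the ball of radius $l$. Applying (I), (II) or (III) to this sequence proves the last assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thr}]
By \eqref{theta},
\[
 \theta=\gamma\log h^{-1}\,\big((\delta_c/\delta)^2-1\big)+\mO(1).
\]
So the two conditions place us in cases (I) and (III) respectively. In these cases all the intensity measures converge, and $\cB$ has probability tending to $1$. For the GAF zeros and for the Ginibre process, the number of points in a compact set has an exponential moment \cite{HKPV}. The method of moments therefore gives convergence in law.
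\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
With $z_j=z_0+h^{1/2}w_j$ we have $D^\delta=h^{-2}|w_1-w_2|^2r_2$ and $t=\gamma|w_1-w_2|^2/2$. The $2$-point density of the GAF zeros is $(\gamma/\pi)^2$ times the first function in the statement \cite{Han,BSZ}. That of the Ginibre process is $(\gamma/\pi)^2(1-\e^{-2t})$.

As $t\to0$ these two functions of $t$ are asymptotic to $t$ and $2t$. Thus $r_2^{\GAF}$ and $r_2^{\Gin}$ are bounded below on compact sets, and the uniform convergence in Theorem \ref{main} gives a relative error $o(1)$.
\end{proof}

\end{document}
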